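# Minimum-weight perfect matching in planar and minor-free graphs below $n^{3/2}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a Las Vegas algorithm for minimum-weight perfect matching in $n$-vertex $H$-minor-free graphs, not necessarily bipartite. For integer weights of absolute value at most $W$, its expected running time is $O(n^{1.487}\log 2W)$. The best previous exponent was $3/2$, even for planar graphs, where it dates from Lipton and Tarjan (1980). The same bound follows for weighted maximum cut and the Chinese postman problem in planar graphs.

## 1. Introduction

### Previous results

Lipton and Tarjan [LT80] solved weighted matching in planar graphs in $O(n^{3/2}\log n)$ time. Their method extends to $H$-minor-free graphs through the separators of Alon, Seymour and Thomas [AST90]. The scaling algorithms of Gabow and Tarjan [GT91] and of Duan, Pettie and Su [DPS18] have the same exponent on these graphs; the latter takes $O(n^{3/2}\log nW)$ time.

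The exponent has been lowered in two special cases.

* **Bipartite graphs.** Asathulla et al. [AKLR18] reached exponent $4/3$ for planar graphs. Lahn and Raghvendra [LR19] reached $6/5$ for planar graphs and $7/5$ for minor-free graphs. Minimum-cost flow now gives almost-linear time [C+22, B+23].
* **Unweighted graphs.** Mucha and Sankowski [MS06] treated planar graphs, and Yuster and Zwick [YZ07] minor-free graphs. An almost-linear algorithm for all unweighted graphs was recently announced [OAI26].

For weighted non-bipartite planar graphs, I know of no earlier algorithm with exponent below $3/2$ and polylogarithmic dependence on $W$. Recent applications still use the Lipton–Tarjan bound [Baz26, FSW26].

### New results

**Theorem 1.** Fix a graph $H$. Let $G$ be an $n$-vertex $H$-minor-free graph that has a perfect matching, with integer edge weights of absolute value at most $W$. A Las Vegas algorithm finds a minimum-weight perfect matching of $G$ in expected time
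$$n^{55/37+o(1)}\log 2W=O(n^{1.487}\log 2W).$$

Arithmetic on $O(\log nW)$-bit numbers has unit cost. The known linear-size reductions to planar perfect matching [Bar90, SWK90] give the following.

**Corollary 2.** The same bound holds in planar graphs for maximum cut with integer weights of either sign (equivalently, zero-field Ising ground states), for minimum-weight $T$-joins, and for the Chinese postman problem.

The gain in the exponent is $1/74$. For arbitrary real weights the Lipton–Tarjan bound is not improved.

### Approach and credit

The starting point is Yuster's idea [Yus08] of using separators of different sizes in one algorithm. He divides the whole graph with larger-than-optimal separators and uses the optimal but slow separators of [AST90] only inside small parts. A general-purpose algorithm then handles the interaction between the parts.

We follow this plan. Our global division cuts far more edges than necessary, and in exchange it cuts no blossom. Optimal separators are used only inside blossoms, which we keep small. The general-purpose algorithm is minimum-cost flow.

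The main new step is Lemma 6. Once the edges between pieces are lengthened, a nearly shortest augmenting path splits into two end parts and a middle part that lies in one piece. We arrange for the end parts to lie in a bipartite network. One flow computation then partitions the relevant part of that network into small alternating trees, so an augmentation takes sublinear time.

Several ingredients are borrowed:

* Penalising boundary edges comes from [AKLR18, LR19].
* Liquidating large blossoms and adding dummy mates come from [DPS18].
* Doubling prices along paths is the multiplicative-weights method for packing paths [GK07].
* Fractional allocations with a margin proportional to blossom size also appear in [OAI26]. We use no result of that paper.

## 2. Preliminaries

We may assume that $H=K_h$ with $h\ge4$ and that $n$ is large. All graphs below have $O(n)$ vertices and edges. The *volume* $\operatorname{vol}(S)$ of a vertex set is the sum of its degrees. The notation $\tilde O$ hides powers of $\log n$. Put
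$$\gamma=\tfrac1{74},\quad T=n^{1/2-\gamma},\quad \sigma=n^{-2\gamma},\quad \theta=\lceil n^{6\gamma}\rceil,\quad g=21\theta,\quad \lambda=1000g^2,$$
$$\kappa=\lceil\log_2 n\rceil,\qquad \Lambda=2\kappa,\qquad s=\kappa n^{1/2+\gamma}.$$
Note that $g^6=O(T)$ and $nT=n^{55/37}$.

### 2.1 States and costs

We use blossoms in Edmonds' sense [Edm65]. A blossom is an odd cycle of vertices and smaller blossoms, joined by *cycle edges*. The matching covers all of its vertices internally except one, the *base*.

A *state* consists of weights $w$, a matching $M$, a laminar family of blossoms, and duals $y_S$ for all singletons and blossoms $S$. It must satisfy three conditions:

* $y_B\ge0$ for every blossom $B$.
* $\operatorname{sl}(e):=w(e)-\sum_{S:\,e\text{ leaves }S}y_S\ge0$ for every edge $e$.
* Matched edges and cycle edges are *tight*, meaning $\operatorname{sl}(e)=0$.

The maximal sets among the singletons and blossoms are the *nodes*. A singleton is its own base. If the base of a node $A$ is matched, $m(A)$ denotes its mate. Put $Y(v)=\sum_{S\ni v}y_S$ and $\operatorname{val}=\sum_S y_S$.

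For any matching $M'$, let $p_S(M')$ be the number of vertices of $S$ that $M'$ does not match inside $S$. The *excess* of $M'$ is
$$\operatorname{ex}(M'):=w(M')+\sum_{v\text{ free in }M'}Y(v)-\operatorname{val}=\sum_{e\in M'}\operatorname{sl}(e)+\sum_B y_B\,(p_B(M')-1)\ \ge 0. \tag{1}$$
We have $\operatorname{ex}(M)=0$. Hence $\operatorname{val}$ is a lower bound on the weight of every perfect matching, and $M$ is optimal if it is perfect. Excess extends affinely to convex combinations of matchings.

A *stem* is an alternating path of even length, possibly zero, that starts at a free vertex. Let $P$ be a stem or an augmenting path. Let $S$ be a set with $p_S(M)=1$, and call its exceptional vertex its base.

A *visit* of $P$ to $S$ is a maximal subpath inside $S$. A visit is *regular* if it contains the base, and is a *detour* otherwise. Counting the ends of visits gives $p_S(M\triangle P)-1=2d_S(P)$, where $d_S(P)$ is the number of detours. The *cost* of $P$ is
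$$c(P):=\operatorname{ex}(M\triangle P)=\sum_{e\in P}\operatorname{sl}(e)+2\sum_B y_B\,d_B(P). \tag{2}$$
For an augmenting path with ends $r,r'$,
$$c(P)=w(M\triangle P)-w(M)-Y(r)-Y(r'). \tag{3}$$
Let $D$ be the minimum cost of an augmenting path.

We use two simple facts.

* **Canonical paths.** Inside a blossom, each vertex is reached from the base by an even alternating path of cycle edges that makes no detour.
* **Prefix rule.** Let a stem $\pi$, ending at $x$, be an initial segment of $P$. Suppose that $x$ is the base of its node, or that the next edge of $P$ leaves that node. Then every detour of $\pi$ to a blossom is a detour of $P$, so $c(\pi)\le c(P)$.

Two operations on a node $X$ turn a state into a state.

* **Peeling by $a$.** Subtract $a$ from $y_X$ and from the weight of the matched edge leaving $X$, if there is one. For a blossom we require $a\le y_X$, and we dissolve it when $y_X=0$. No slack decreases. By (3), an augmenting path becomes costlier by $a$ if it contains the base of $X$, and keeps its cost otherwise.
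* **Stiffening by $a$.** Add $a$ to $y_X$ and to the weights of all edges leaving $X$. Slacks do not change, and $\operatorname{ex}(M')$ grows by $a(p_X(M')-1)$.

A list of paths has *congestion* at most $\Lambda$ if no vertex lies on more than $\Lambda$ of them.

**Lemma 3.** If the augmenting paths $Q_1,\dots,Q_j$ have congestion at most $\Lambda$, then
$$x=\chi_M+\frac1{2\Lambda}\sum_i(\chi_{M\triangle Q_i}-\chi_M)$$
is a convex combination of matchings.

*Proof.* We check Edmonds' inequalities for the matching polytope. Nonnegativity and the degree constraints are immediate. For an odd set $S$ we need $p_S(x):=|S|-2x(E(S))\ge1$.

Let $p=p_S(M)$. If $p=1$, no path decreases $p_S$. If $p\ge3$, a path decreases $p_S$ by at most the number of the $p$ exceptional vertices that it contains. So $p_S(x)\ge p/2\ge1$. ∎

### 2.2 Edmonds' search

The search maintains alternating trees of tight edges on the nodes, one rooted at each free node. It may start from any such forest. Nodes at even depth are *outer*, nodes at odd depth are *inner*, and the rest are *unlabelled*.

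As time passes, $y$ rises at rate 1 on outer nodes and falls at rate 1 on inner nodes. Trees grow and outer blossoms form in the usual way. A non-outer node that is a blossom with $y=0$ is dissolved at once. When a tight edge joins outer nodes of two trees, we augment and discard those two trees. The other trees remain. By (1), every fixed matching $M'$ satisfies
$$\frac{d}{d\tau}\operatorname{ex}(M')=\sum_{v\text{ free in }M'}\frac{dY(v)}{d\tau}-(\text{number of trees}). \tag{4}$$

**Lemma 4.** Up to logarithmic factors, the time of a search is linear in the size of the graph plus the total volume of the discarded trees.

*Proof.* We use the data structures of [GMG86]. Each node stores its vertices in a balanced tree that supports splitting, concatenation and a common offset to $Y$. Each non-outer vertex keeps a heap of its edges to outer vertices, and the balanced tree maintains the minimum over the node. Global heaps hold the times of the next events.

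The edges at a vertex are scanned only when it becomes outer or ceases to be outer. It ceases to be outer only when its tree is discarded. Growing and shrinking are charged to the vertices that become outer. Dissolving a blossom is charged to its creation or to the input. An augmentation changes the matching only inside its two trees. ∎

Suppose the weights are even, the duals are integers, and all free vertices have $Y$ of equal parity. Tight edges then join vertices with $Y$ of equal parity, so all events occur at integer times. *Step $\tau$* is the interval $(\tau,\tau+1)$. A subscript $\tau$ denotes a value at time $\tau$.

**Lemma 5.** In such a search, up to the first augmentation, outer vertices stay outer and the following hold.

(a) An augmenting path $Q$ has $c_\tau(Q)=c_0(Q)-2\tau$. The first augmentation occurs at time $D/2$, along a path of minimum cost.

(b) The cost of a stem is constant in steps where its last vertex is outer. It falls by at least 1 in every other step.

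(c) A path $P$ has a detour to an outer node in at most $c_\tau(P)/2$ of the steps before time $\tau$.

(d) A stem with cost $a$ at time $\tau$ has a detour to a node in at most $a^2$ of the steps from $\tau$ on.

(e) Call an edge *bad* if it joins an inner node to another non-outer node. Define the number of *defects* of a matching $M'$ as its number of bad edges plus $\sum_{\text{nodes }X}(p_X(M')-1)$. In step $\tau$ this number is at most $\operatorname{ex}_\tau(M')+\operatorname{ex}_{\tau+1}(M')$.

(f) Suppose a stem has cost at most $a$ at time $\tau$ and no detour to a node in step $\tau$. Then it passes through nodes $X_0,A_1,X_1,\dots,A_j,X_j$, where $m(A_i)$ is the base of $X_i$. All vertices of all the $X_i$ are outer in step $\tau+a$.

(g) Let $O$ be a non-root outer node in step $\tau'$, and suppose it contains a vertex that was outer in step $\tau\le\tau'$. Let $A$ be the node containing $m(O)$ in step $\tau$. Then $m(A)\in O$.

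*Proof.* Parts (a) and (b) follow from (4), since the path found by the search has cost zero.

(c) In each such step a blossom with a detour gains 1 in dual value. That value never falls afterwards. Now use (2).

(d) Outer nodes account for at most $a/2$ steps, by (b) and (c). A blossom that is a non-outer node in step $\tau$ or later already had $y\ge1$ at time $\tau$. So the stem has detours to at most $a/2$ such blossoms.

Fix one of them, $B$, and let $x$ be the last vertex of a detour to $B$. While $B$ is a node, the prefix ending at $x$ is a stem of cost at most $a$. By (b), $B$ is a non-outer node for at most $a$ steps. The total is at most $a/2+a^2/2\le a^2$.

(e) Non-outer nodes that are blossoms have $y\ge1$ at time $\tau$. At time $\tau+1$, outer blossom nodes have $y\ge1$ and bad edges have slack at least 1. Now use (1).

(f) The form of the stem follows because every visit contains a base. For $v\in X_i$, extend the prefix ending at the base of $X_i$ by the canonical path to $v$. This stem has cost at most $a$, so (b) applies.

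(g) Let $v$ be the given vertex. Its tree path $\psi$ in step $\tau'$ is a stem of cost zero that stays in $O$ after passing $m(O)$. By (b), $\psi$ also has cost zero at time $\tau$. The vertex $m(O)$ is inner in step $\tau'$, so $A$ is non-outer. Hence the visit of $\psi$ to $A$ is regular.

If $\psi$ entered $A$ by its matched edge, the base of $A$ would end a stem of cost zero and would be outer by (b). So $\psi$ leaves $A$ by that edge. Thus $m(A)$ comes after $m(O)$ on $\psi$, and $m(A)\in O$. ∎

### 2.3 Results used without proof

**(R1)** [LT80, AST90, GMG86] In a $b$-vertex $H$-minor-free graph, a maximum-weight matching, together with Edmonds' optimal duals and blossoms, can be found in $\tilde O(b^{3/2})$ time. The algorithm recurses on an $O(\sqrt b)$ separator and inserts each separator vertex with one search.

**(R2)** [YZ07] A maximum-cardinality matching of an $H$-minor-free graph can be found with high probability in $O(n^{1.326})$ time. One search verifies the answer, so the algorithm can be made Las Vegas.

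**(R3)** [B+23, BNW22] Minimum-cost flow with $O(n)$ arcs and polynomially bounded integer data can be solved in $n^{1+o(1)}$ expected time. Optimal integer potentials are obtained in the same time, by shortest paths in the residual graph.

**(R4)** [CGL+20] Given $\eta\in(0,1)$, one can delete at most an $\eta$ fraction of the edges in $n^{1+o(1)}$ time so that every remaining component has conductance at least $\eta/n^{o(1)}$. By [CS22], an $H$-minor-free graph of conductance $\phi$ and maximum degree $d$ has $O(d/\phi^2)$ vertices.

**(R5)** [DPS18, Section 2, procedure SearchOne] From a state with even weights and duals, one can perform $k$ phases in $O(kn)$ time with the following properties. Matched vertices stay matched. Each phase raises $Y$ by 1 at every vertex that stays free, and raises blossom duals only on disjoint blossoms, by 1 each. The result becomes a state after each weight is changed by at most 2. (In [DPS18] the vertex duals are our $-Y(v)$ and the blossom duals are our $2y_B$.)

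## 3. Finding many cheap augmenting paths

**Lemma 6.** Consider a state with even weights and duals, and a partition of the vertices into $O(1/\sigma)$ *pieces* of volume $O(\sigma n)$. Assume that:

* every blossom and every matched edge lies inside a piece;
* every edge between pieces has slack at least $\lambda$;
* $2\lambda\le D<\delta$, where $\delta\ge\kappa T$.

Let $q$ be an integer with $\sigma^{-2}\le q\le\theta$. A randomized procedure returns vertex-disjoint augmenting paths, each of cost at most $6\delta$. It takes expected time $n^{1+o(1)}$, plus $\tilde O(\sigma n)$ per returned path.

If there is a list $\mathcal Q$ of $q$ augmenting paths of cost at most $D+\theta$ and congestion at most $\Lambda$, then the expected number of returned paths is $\Omega(\sigma^2q/\kappa)$.

The rest of this section proves the lemma. The procedure works on a copy of the state and does not know $\mathcal Q$. Throughout, $Q$ denotes a member of $\mathcal Q$.

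### 3.1 The middle of a path lies in one piece

Run the search until time $t=D/2$, without augmenting. Choose $t_1$ uniformly from $\{t-10\theta,\dots,t-1\}$ and put $t_0=t_1-200g^2\ge0$. The nodes in step $t_1$ are called *cells*. By Lemma 5(a), $c_t(Q)\le\theta$ and $c_{t_1}(Q)\le g$.

By Lemma 5(c), the following event fails with probability at most $1/20$.

> **(E1)** $Q$ has no detour to an outer cell.

Call a cell *spanning* if it is not inside a piece. A spanning cell was formed by the search, so it is outer. It has a cycle edge between two pieces. The slack of that edge fell from at least $\lambda$ to zero, at rate at most 2, and only while one of its ends was outer. Since $\lambda>2(t_1-t_0)$,

$$\text{every spanning cell contains a vertex that is outer in step }t_0. \tag{5}$$

Call a stem *good* if it has cost at most $g$ at time $t_0$, its last vertex is outer in step $t_0$, and it has no detour to an outer cell.

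Suppose a stem follows $Q$ from one end until it enters the cell $O$ containing its last vertex. We say that it *covers* the vertices of $Q$ from that end through the whole visit of $Q$ to $O$.

**Lemma 7.** Under (E1), there are two good stems $\pi_1,\pi_2$ and a piece $R(Q)$ such that every vertex of $Q$ is covered by $\pi_1$ or $\pi_2$, or lies in a cell inside $R(Q)$.

*Proof.* A *crossing* is an edge of $Q$ between pieces that is not inside a cell, or a visit of $Q$ to a spanning cell. For each crossing we find a good stem that covers $Q$ from one end up to the crossing. If the crossing is a visit, the stem covers it too.

An edge crossing is unmatched, so deleting it splits $Q$ into two stems. By the prefix rule, both have cost at most $g$ at time $t_1$ and no detour to an outer cell. By (2), their costs at time 0 sum to at most $2t+\theta-\lambda$. So one of them has initial cost at most $t_0$. By Lemma 5(b), its last vertex is outer from step $t_0$ on, and its cost is constant from then on. It is good.

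Now consider a visit to a spanning cell $O$. It contains the base of $O$. Take the stem that follows $Q$ to this base from the side of its matched edge; the stem is trivial if the base is free. Extend it by the canonical path to the vertex given by (5). The result has cost at most $g$ at time $t_1$, hence also at time $t_0$. It is good.

Let $\pi_1$ be the stem of the last crossing handled from the first end of $Q$. Let $\pi_2$ be the stem of the first crossing handled from the other end. Use a trivial stem where there is no such crossing. The uncovered vertices form a subpath that meets no spanning cell and has no edge between pieces. ∎

Next choose $t_2$ uniformly from $\{t_0,\dots,t_0+100g^2-1\}$. Given (E1), Lemma 5(d) shows that the following event fails with probability at most $4/100$.

> **(E2)** Neither $\pi_1$ nor $\pi_2$ has a detour to a node in step $t_2$ or in step $t_2+g$.

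### 3.2 Gadgets and hubs

A good stem need not alternate between outer and inner cells. It may pass through unlabelled remains of a recently dissolved blossom. We therefore group those remains together.

For a non-root outer cell $O$, let $A(O)$ be the node containing $m(O)$ in step $t_2$. This node is non-outer, so it lies inside a piece. Call $O$ *principal* if $m(A(O))\in O$. Distinct principal cells have distinct sets $A(O)$.

For principal $O$, let $\Gamma(O)$ be the union of the cells other than $O$ whose base lies in $A(O)$. These sets are pairwise disjoint. Write $A=A(O)$. Every vertex of $A$ has its mate in $A\cup O$, which has three consequences.

1. $\Gamma(O)$ has no free vertex. The only matched edge leaving it joins $m(O)$ to $O$.
2. $\Gamma(O)$ contains no principal cell $O'$. Otherwise the inner vertex $m(O')$ would lie in $A$, giving $A(O')=A$.
3. $\Gamma(O)$ lies inside a piece. Indeed, by (5) and Lemma 5(g), every spanning cell is a root or is principal.

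The *gadgets* are the sets $\Gamma(O)$, together with each inner cell not contained in one of them. The *hubs* are the outer cells that lie in no gadget. Root cells and principal cells are hubs.

Each gadget $\Gamma$ has $p_\Gamma(M)=1$. Its base lies in an inner cell and is matched to a hub. This pairs the gadgets with the non-root hubs.

**Lemma 8.** Under (E1) and (E2), each of $\pi_1,\pi_2$ alternates between hubs and gadgets. It starts and ends in a hub, and it leaves each gadget by the matched edge at the gadget's base.

*Proof.* Let $\pi$ be one of the two stems. Let $X_0,A_1,X_1,\dots,X_j$ be its nodes in step $t_2$, as in Lemma 5(f). All vertices of the $X_i$ are outer in step $t_2+g$. Let $O_i$ be the outer cell containing the base of $X_i$. Then $O_0$ is a root. Also $X_j\subseteq O_j$, since $X_j$ is already outer in step $t_2$.

We claim that $\pi$ enters each non-root $O_i$ by its matched edge. Otherwise it leaves $O_i$ by that edge and reaches $z=m(O_i)$, which is inner in step $t_1$. Let $A'$ be the node of $z$ in step $t_2+g$. Lemma 5(f), applied in that step, shows that $\pi$ goes on from $z$ to $m(A')$. But $m(A')\in O_i$ by Lemma 5(g). So $\pi$ visits $O_i$ twice, which contradicts goodness.

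Now let $O_i\ne O_{i+1}$, and consider the part of $\pi$ strictly between these cells. It lies in $X_i\cup A_{i+1}$, and its vertices that are non-outer in step $t_1$ lie in $A_{i+1}$. It ends at $m(O_{i+1})$. Hence $A(O_{i+1})=A_{i+1}$, and $O_{i+1}$ is principal.

A non-outer cell on this part is contained in $A_{i+1}$. For an outer cell $O'$ on this part, the inner vertex $m(O')$ also lies on the part, so it lies in $A_{i+1}$. Its mate, the base of $O'$, is not in $O_{i+1}$ and therefore lies in $A_{i+1}$. So the whole part lies in $\Gamma(O_{i+1})$. ∎

**Lemma 9.** Under (E1), $Q$ has $O(g^2)$ detours to gadgets in total.

*Proof.* Gadgets that are single inner cells account for at most $g/2$ detours, by (2). Let $\Gamma=\Gamma(O)$ and $A=A(O)$. We show that $d_\Gamma(Q)\le4d_A(Q)$. This suffices, because $\sum_A d_A(Q)\le c_{t_2}(Q)/2=O(g^2)$.

A non-outer cell that meets $A$ lies inside $A$. Each outer cell is visited at most once, and that visit contains its base. So every visit to $\Gamma$ meets $A$.

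Let $S$ be a visit to $A$. An outer cell with base outside $A$ meets $S$ in an initial or final segment. The cell $O$ meets $S$ in a subpath. All other vertices of $S$ lie in $\Gamma$. So $S$ meets at most two visits to $\Gamma$. This proves the bound when $d_A(Q)\ge1$.

Suppose $d_A(Q)=0$ and $Q$ meets $A$. Then $m(A)\in O$ is adjacent on $Q$ to the unique visit $S$. So $O$ also meets $S$ in an end segment, and $Q$ visits $\Gamma$ only once. Since $Q$ meets $O$, it contains $m(O)$. The visit is therefore regular. ∎

### 3.3 A bipartite network

Choose $\tau_1$ uniformly from $\{0,\dots,100g^2-1\}$, and then $\tau^*$ uniformly from $\{\tau_1+3g,\dots,\tau_1+100g-1\}$.

For each gadget $\Gamma$, restrict the state of time $t_1$ to $G[\Gamma]$. The base of $\Gamma$ is then the only free vertex. Run a *backward search* from it, with a new clock. At the start of step $\tau_1$, stiffen every non-outer node by $200g$. Continue to the start of step $\tau^*$. No blossom is dissolved after the stiffening.

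A *passage* is a regular visit of $Q$ to a gadget, read starting from the base. It is a stem of that gadget's search. By (2), the initial costs of all passages of $Q$ sum to at most $g$. By Lemma 5(c,d), the following event fails with probability at most $1/100+1/194<2/100$.

> **(E3)** No passage has a detour to a node in step $\tau_1$, or to an outer node in step $\tau^*$.

Call the final outer nodes of the backward searches *odd*. Call their final inner nodes, and all hubs, *even*.

Under (E3), a passage has no detour to a final node. By Lemma 5(f) at time $\tau_1$, every node that it enters by a matched edge is odd. The node before such a node is its mate and so is even. Thus each passage alternates between odd and even nodes, and it starts and ends in an odd node.

Put the new blossoms and duals back into the whole graph, applying each stiffening to all edges that leave its node. Subtract $\tau^*$ from $y$ on every odd node. Add $\tau^*$ to $y$ on every even node inside a gadget. Let $\ell(e)$ be the resulting slacks. The duals may be infeasible for now.

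The *network edges* are the edges from a hub to an odd node, and the edges between an even node and an odd node of one gadget. They have $\ell(e)\ge0$:

* For an edge at a hub, the search raised $Y$ at the other end by at most $\tau^*$.
* For an edge inside a gadget, the two shifts cancel.

All edges of $M$ have $\ell(e)=0$.

Under (E1)–(E3), each of the two covered parts of $Q$ is a path in this bipartite network, and
$$\text{its network edges have total $\ell$-length at most }g. \tag{6}$$
To see this, take one of its passages $\psi$, ending at $v$, and the edge $e$ of $Q$ from $v$ to a hub. Let $\xi$ be the net change of $Y(v)$ during the search, not counting stiffening. By (4), the search changed the cost of $\psi$ by $\xi-\tau^*$. The slack of $e$ changed by $\tau^*-\xi$. So their sum is what it was at time $t_1$. Summing over the passages gives (6).

### 3.4 Small trees from one flow computation

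Put
$$N=\lfloor q/(16\Lambda)\rfloor,\qquad \nu=\lceil\operatorname{vol}(V)/N\rceil,\qquad L=2g+1.$$
Remove from the network each gadget of volume more than $\nu$, together with its hub. At most $N$ gadgets are removed. Give each remaining odd or even node $X$ the mass $\mu_X=\operatorname{vol}(X)/\nu$. The total mass is at most $N$.

Using (R3), solve the following uncapacitated minimum-cost flow problem.

* An even node $X$ has supply $1-\mu_X$. An odd node $a$ has demand $1+\mu_a$.
* A network edge $e$ is an arc from its even end to its odd end, with cost $\ell(e)$.
* An extra vertex balances the total supply. It can send flow to every node at cost $L$, and can receive flow from even nodes at cost 0.

Scaling by $\nu$ makes the supplies integral. Arcs of cost above $L$ can be omitted.

Let $x$ be an optimal flow. Let $u$ be optimal potentials, with value 0 at the extra vertex. Then $0\le u\le L$. Each network edge $e=Xa$ satisfies $u_a\le u_X+\ell(e)$, with equality if $x_e>0$. Put $u=0$ on nodes outside the network.

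Give each free vertex the *charge* $u_X$ of its hub. Give each matched network edge $Xa$ the charge $u_X-u_a\ge0$. The dual objective $\sum_a(1+\mu_a)u_a-\sum_X(1-\mu_X)u_X$ is nonnegative. Hence
$$\text{total charge}=\sum_Xu_X-\sum_au_a\le NL. \tag{7}$$

Call a network node *served* if its potential is less than $L$. Call $Q$ *useful* if it satisfies (E1)–(E3), contains the base of no removed gadget, and carries total charge at most $g$. By (6), every node on a covered part of a useful path has potential at most $2g$, and so is served.

Each $Q$ fails one of (E1)–(E3) with probability at most $0.11$. By Markov's inequality, with probability at least $3/4$, at least $q/2$ paths satisfy all three. The other two conditions exclude at most $\Lambda N+\Lambda NL/g\le4\Lambda N\le q/4$ paths. Therefore
$$\Pr[\text{at least }q/4\text{ paths are useful}]\ge3/4. \tag{8}$$

**Lemma 10.** In $\tilde O(n)$ time one can find a forest $F$ spanning the served nodes such that:

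* every edge of $F$ carries flow in $x$;
* every odd node has degree 2;
* every tree has volume at most $3\nu$.

*Proof.* By complementary slackness, a served odd node $a$ receives all of its demand from served even nodes. A served even node $X$ sends at most $1-\mu_X$. Keep only the flow into served odd nodes. Make its support a forest by cancelling undirected cycles with dynamic trees [ST83]; this preserves the total at each node.

Root each support tree at an even node. Every odd node has a child, since its demand exceeds 1.

For an even node $X$, define a cluster $C(X)$ recursively. It contains $X$. For each child $a$ of $X$ that has exactly one child $X'$, it also contains $a$ and $C(X')$.

We claim that $\mu_X$ plus the flow from $X$ to its children is at least $\mu(C(X))$. By induction, such an $X'$ sends at most $1-\mu(C(X'))$ to $a$. So $X$ sends at least $\mu_a+\mu(C(X'))$ to $a$, which proves the claim. In particular $\mu(C(X))\le1$.

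Let $F$ contain both edges at each odd node with one child. At each other odd node, let it contain the edges to two of its children. Each tree of $F$ is one cluster, or two clusters joined by an odd node. Odd nodes have mass at most 1. ∎

### 3.5 Restoring feasibility

Stiffen every node by $2\tau^*$. Subtract $u_X$ from $y_X$ on even nodes, and add $u_a$ to $y_a$ on odd nodes. Finally, *repair* each edge of negative slack by raising its weight until it is tight.

Since $\tau^*\ge L$, the duals are now feasible. No network edge, matched edge, or edge inside a node is repaired. Each repair is $O(\tau^*)=O(g^2)$. The edges of $F$ are tight.

Write $\widehat{\operatorname{ex}}$ for the new excess. The slack of a matched network edge is its charge, and all other matched edges are tight. By (7), $\widehat{\operatorname{ex}}(M)\le NL\le\delta$.

For an $M$-augmenting path $P$, put $\hat c(P)=\widehat{\operatorname{ex}}(M\triangle P)-\widehat{\operatorname{ex}}(M)$. This is the right side of (3) for the new weights and duals. Free vertices lie in hubs. So $\hat c(P)-c_{t_1}(P)$ is a sum of nonnegative terms, coming from the stiffenings, the repairs, and the potentials of the two end hubs. Consequently
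$$c_0(P)\le\hat c(P)+\delta. \tag{9}$$

**Lemma 11.** Every useful $Q$ has $\hat c(Q)=O(g^6)$, and hence $\hat c(Q)\le\delta$.

*Proof.* By Lemma 5(e), $M\triangle Q$ has at most $2g$ defects in step $t_1$ of the forward search.

Next restrict $M\triangle Q$ to each gadget. These restrictions have total initial excess at most $g$. The stiffening at time $\tau_1$ adds at most $200g^2$, because every stiffened blossom had $y\ge1$ at time $t_1$.

The restriction to $\Gamma$ has $1+2d_\Gamma(Q)$ free vertices. By (4) and Lemma 9, the total excess grows by $O(g^2)$ per backward step. It therefore stays $O(g^4)$ up to time $\tau^*+1$. By Lemma 5(e), the restrictions have $O(g^4)$ defects in step $\tau^*$.

It follows that all stiffenings together add $O(g^6)$ to the cost of $Q$. The end potentials add at most $2L$. It remains to show that $O(g^4)$ edges of $Q$ are repaired. There are four kinds of edge.

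1. *Both ends lie outside gadgets.* The slack did not decrease.
2. *Both ends lie in one gadget.* Apart from stiffening, the shifts made after the backward search do not raise the dual of an odd node. So a repaired edge joins an even node to a non-odd node. It is bad in the backward search, and there are $O(g^4)$ such edges.
3. *The edge leaves a gadget to which $Q$ has a detour.* There are $O(g^2)$ such edges, by Lemma 9.
4. *The edge $e$ is any other unmatched edge leaving a gadget.* Each end of $e$ that lies in a gadget is the last vertex of a passage, so it lies in an odd node. If $e$ has an end in a hub, it is a network edge and is not repaired. Otherwise it joins a passage to another passage or to an unlabelled cell.

To count the remaining edges of the fourth kind, consider a passage with no bad edge and no detour to a cell in forward step $t_1$. It starts in an inner cell and alternates between inner and outer cells, leaving each outer cell by its matched edge. So it ends in an inner cell. Thus $e$ is bad in step $t_1$, or is adjacent to a passage containing a defect of that step. There are $O(g)$ such edges. ∎

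### 3.6 The final search

Root each tree of $F$ at an even node, and match each odd node to its child. Add the edges of $M$ between unserved nodes. These edges are tight, since their ends both have potential $L$ or both lie outside the network. Complete the matching inside the nodes, and call it $M'$.

The $M$-mate of a served non-root even node is served. Hence $|M'|=|M|$. We now have a state with matching $M'$, in which $F$ is an alternating forest.

Choose a piece $R$ uniformly at random, and do the following.

1. Contract every node that is not inside $R$ to a single vertex.
2. Keep the edges of $M$, and the edges whose end nodes are each served or inside $R$. Delete all other edges.
3. Start the search from $F$, with the other free nodes as one-node trees. Stop at time $\delta$ or after $K=\lceil\sigma N\rceil$ augmentations.

Let $k$ be the number of augmentations and $M''$ the final matching.

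**Running time.** Contracted nodes are never dissolved. So a node of $F$ outside $R$ stays in its initial tree until that tree is discarded. Unserved nodes outside $R$ have degree at most 1.

At any time, therefore, a tree contains only vertices of its own initial tree, of discarded initial trees, of $R$, and pendant vertices attached to $R$. Its volume is $O(K\nu+\sigma n)=O(\sigma n)$. By Lemma 4, the search takes $\tilde O(n+k\sigma n)$ time.

**Output.** The matching $M''$ has excess zero when the search stops. By (4), $\widehat{\operatorname{ex}}(M'')\le2k\delta$. The set $M\triangle M''$ contains $k$ disjoint $M$-augmenting paths $P_1,\dots,P_k$. Let $U$ be their union. Excess is affine and nonnegative, so
$$\sum_i\hat c(P_i)=\widehat{\operatorname{ex}}(M'')-\widehat{\operatorname{ex}}(M''\triangle U)\le2k\delta.$$
Lift the $P_i$ through the contracted nodes along canonical paths. This preserves $\hat c$ and disjointness. By (9), their original costs sum to at most $3k\delta$. Return those of cost at most $6\delta$. There are at least $k/2$ of them.

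**Expected yield.** Let $j_R$ be the number of useful paths with $R(Q)=R$. Each of them survives as an augmenting path of the contracted graph. Its covered parts make only regular visits, to served nodes. Its other vertices lie in nodes inside $R$, by Lemma 7 and because every gadget lies inside a piece.

Apply Lemma 3 to these paths. The resulting fractional matching has $j_R/\Lambda$ fewer free vertices than $M$. By Lemma 11, its initial excess is at most $\delta+j_R\delta/(2\Lambda)$.

If $k<K$, the search ran until time $\delta$. By (4), this excess fell by at least $\delta(j_R/\Lambda-2k)$. It remains nonnegative, so in all cases
$$k\ge\min\{K,\ j_R/(4\Lambda)-1\}.$$

In the event of (8), $\sum_Rj_R\ge q/4$. The values of $k$ over all choices of $R$ then sum to at least
$$\min\{K,\ q/(16\Lambda)-O(1/\sigma)\}=K.$$
There are $O(1/\sigma)$ pieces, so $\mathbb E[k]=\Omega(\sigma K)=\Omega(\sigma^2q/\kappa)$. This proves Lemma 6. ∎

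## 4. One round

Changes of weights are measured in the $\ell_1$ norm.

**Lemma 12.** Consider a state on an $H$-minor-free graph with $f>T$ free vertices, in which all blossoms have volume at most $2s$. In expected time $n^{1+o(1)}T$ one can find a new state satisfying one of the following.

* **(A)** The number of free vertices falls by $\Omega(f/\kappa^2)$. The weights change by $O(n\kappa^5)$, and $\operatorname{val}$ falls by at most $O(n\kappa^5)$.
* **(B)** The number of free vertices does not grow. The weights change by $O(n\kappa^4)$, and $\operatorname{val}$ rises by at least $n\kappa^5/4$.

Every new blossom has volume at most $s$.

*Proof.* We first make all weights and duals even. For a blossom $B$, put $Z(B)=\sum_{B'\supseteq B}y_{B'}$. Round every $Y(v)$, every $Z(B)$ and every slack down to an even integer. These values determine a new state.

Each weight changes by $O(1)$. Moreover
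$$\operatorname{val}=\sum_vY(v)-\sum_B(k_B-1)Z(B),$$
where $k_B$ is the number of children of $B$. So $\operatorname{val}$ changes by $O(n)$. Call the rounded state $\Sigma^\circ$. Let $\delta$ be an even integer in $[n\kappa^5/f,\ 2n\kappa^5/f]$.

**Large blossoms.** The state we output acquires new blossoms only during at most $\delta$ steps of a search or phases of (R5). In each step or phase, $O(n/s)$ blossoms of volume above $s$ gain dual value. At the end we peel away all new blossoms of volume above $s$, from the top down. This changes the weights and $\operatorname{val}$ by $O(\delta n/s)=O(n\kappa^4)$.

**Case 1: $f>n^{1/2+\gamma}$.** Run $\delta=\tilde O(T)$ phases of (R5). Suppose $f'$ free vertices remain. The final matching has excess zero in the final state and nonnegative excess in $\Sigma^\circ$. By (1), $\operatorname{val}$ has risen by at least $\delta f'-O(n)$. We obtain (A) if $f'\le f/2$, and (B) otherwise.

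**Case 2: $f\le n^{1/2+\gamma}$.** Now $\delta\ge\kappa^5T$. Put $q=\lceil\sigma^{-2}f/T\rceil$, so that $\sigma^{-2}\le q\le\theta$.

*Pieces.* Call a vertex *heavy* if its degree exceeds $2s$. Heavy vertices lie in no blossom. Let $G'$ be the graph without the unmatched edges at heavy vertices. A *block* is a free node or a matched pair of nodes. Blocks are connected and have volume at most $4s$ in $G'$.

Contract each block of $G'$ and subdivide each remaining edge. Attach to each block as many leaves as its volume. The resulting graph is $H$-minor-free, has $O(n)$ edges, and has maximum degree $O(s)$.

By (R4), we can delete at most $n/\lambda$ of its edges so that every component has at most
$$s\lambda^2n^{o(1)}=n^{62\gamma+o(1)}\le\sigma n$$
vertices. The leaves show that the blocks in one component have total volume at most $\sigma n+n/\lambda=O(\sigma n)$. Merge these groups of blocks greedily into $O(1/\sigma)$ pieces of volume $O(\sigma n)$.

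At most $n/\lambda$ edges of $G'$ join different pieces. Add $\lambda$ to the weight of each.

*Prices.* To *raise the price* of a vertex $v$ by $a$, peel a total of $a$ from the successive nodes containing $v$. Initially give price $\delta$ to heavy vertices, price $\lambda$ to the other free vertices, and price 2 to all the rest.

Costs of augmenting paths only increase under peeling. We claim that every augmenting path always satisfies
$$c(P)\ge\sum_{v\in P}\operatorname{price}(v). \tag{10}$$
Let $\rho_S$ be the amount peeled from a set $S$ that meets $P$. If $P$ contains the base of $S$, the peeling added $\rho_S$ to its cost. Otherwise $P$ has a detour to $S$, which already contributed at least $2\rho_S$ to its cost in $\Sigma^\circ$. Every unit of price on $P$ was peeled from a set that meets $P$. This proves (10).

*Packing paths.* To *accept* a path, double the prices of its vertices. The matching is not changed. Let $D$ refer to $G'$. While $D<\delta$ and fewer than $f/\kappa$ paths have been accepted, do one of the following.

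* With probability $1/q$, run an *exact batch*: find a minimum-cost augmenting path and accept it, $q$ times in succession. Stop early if $D\ge\delta$.
* Otherwise, call Lemma 6 on $G'$ and accept all the returned paths.

The hypothesis $D\ge2\lambda$ of Lemma 6 follows from (10). Accepted paths have cost at most $6\delta$. By (10), their congestion is at most $\log_2(6\delta)\le\Lambda$, and each acceptance raises prices by at most $6\delta$ in total. At most $2f/\kappa$ paths are accepted.

To bound the number of iterations, let $D^*=D$ if $D<\delta$, and $D^*=\delta+\theta$ otherwise. Define
$$\Phi=\frac{qD^*}{\theta}+\frac{\kappa}{\sigma^2q}\cdot(\text{number of accepted paths}).$$
This quantity never decreases. Consider the exact batch that would start from the current state.

* If it would raise $D^*$ by at least $\theta$, then $\Phi$ grows by at least 1 in expectation.
* Otherwise its $q$ paths have current cost at most $D+\theta$ and congestion at most $\Lambda$. By Lemma 6, $\Phi$ grows by $\Omega(1)$ in expectation.

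Our choice of parameters gives
$$\Phi=\tilde O\!\left(\frac{n}{\sigma^2T\theta}+T\right)=\tilde O(T).$$
So the expected number of iterations is $\tilde O(T)$. Each takes $n^{1+o(1)}$ expected time, apart from the per-path time in Lemma 6. The per-path time sums to $\tilde O(f\sigma n)=\tilde O(nT)$.

*If the loop ends with $D\ge\delta$.* By (10), paths through heavy vertices also cost at least $\delta$. So a search in the whole graph runs for $\delta/2-1$ steps without augmenting. It raises $\operatorname{val}$ by $f(\delta/2-1)$.

The added edge lengths and all the prices total
$$O(n+f\lambda+\delta n/s+\delta f/\kappa)=O(n\kappa^4).$$
This bounds both the change in the weights and the loss in $\operatorname{val}$. We obtain (B).

*Otherwise,* the number $j$ of accepted paths is at least $f/\kappa$. Return to $\Sigma^\circ$, where these paths have total cost at most $6j\delta$. While an accepted path has a detour to some node, peel that node completely. By (2), at most $3j\delta$ is peeled. The paths then have total cost $O(\Lambda j\delta)$.

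Lower the weights of their edges between nodes until those edges are tight. The total change is $O(\Lambda j\delta)=O(n\kappa^5)$.

Contract all nodes and keep the tight edges. This graph is $H$-minor-free, and the accepted paths are augmenting paths in it, with congestion at most $\Lambda$. By Lemma 3, a maximum matching gains at least $j/(2\Lambda)$ edges. Find one with (R2) and complete it inside the nodes. We obtain (A). ∎

## 5. Scaling: proof of Theorem 1

If $\log W>n^\gamma$, the $\tilde O(n^{3/2})$ separator algorithm already meets the claimed bound. So assume $\log W\le n^\gamma$.

We maintain a graph $G^+$, obtained from $G$ by attaching pendant *dummy* vertices, with true weights $w$. It is $H$-minor-free. Between scales we hold a state on $G^+$ with a perfect matching, whose weights $\tilde w$ satisfy $\|\tilde w-w\|_1\le\Delta$.

Initially $G^+=G$, all duals and $\tilde w$ are zero, the matching comes from (R2), and $\Delta=O(nW)$. Each scale halves $\Delta$, so there are $O(\log nW)$ scales.

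A scale adds at most $T$ dummies, and increases the volume of a blossom by at most 1. Thus $G^+$ always has $O(n)$ vertices and edges, and all blossoms have volume at most $2s$.

Let $M_0$ be the perfect matching at the start of a scale. The scale has three steps.

**Step 1: return to the true weights.** Lower each $y_{\{v\}}$ by $\sum_{e\ni v}|\tilde w(e)-w(e)|$. The duals are now feasible for $w$, and $\operatorname{val}\ge w(M_0)-3\Delta$. Tightness may have been lost.

For each node $X$, use (R1) to solve maximum-weight matching on $G^+[X]$ with gains $Y(a)+Y(b)-w(ab)$. This gives duals $\alpha_v\ge0$ and $z_B\ge0$ that minimise
$$\sum_v\alpha_v+\sum_Bz_B\frac{|B|-1}{2}$$
subject to
$$\alpha_a+\alpha_b+\sum_{B\supseteq\{a,b\}}z_B\ge Y(a)+Y(b)-w(ab).$$
Equality holds on the matched edges and the cycle edges.

Take the union of these matchings and blossom families. Replace $Y$ by $Y-\alpha$ and put $y_B=z_B/2$. This is a state for $w$. Edges between old nodes remain feasible because no $Y(v)$ increased.

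The choice $\alpha=0$ with $z$ equal to twice the old blossom duals is feasible in each subproblem. Since $\operatorname{val}=\sum_vY(v)-\sum_B(|B|-1)y_B$, the value has not decreased.

Every new blossom lies inside an old one. This step takes $\tilde O(n\sqrt s)=O(nT)$ time.

**Step 2: run rounds.** Take as the unit of weight a power of 2 within a factor 2 of $\Delta/(n\kappa^{10})$. Apply Lemma 12 until at most $T$ vertices are free. There are $O(\kappa^3)$ rounds of type (A).

Consider the quantity $\operatorname{val}-\|\tilde w-w\|_1$. It starts at no less than $w(M_0)-3\Delta$. By (1), it never exceeds $w(M_0)$. A round of type (B) raises it by $\Omega(\Delta/\kappa^5)$, and a round of type (A) lowers it by $O(\Delta/\kappa^5)$. So there are $O(\kappa^5)$ rounds of type (B).

The total change in the weights is therefore
$$O(\kappa^3)\cdot O(\Delta/\kappa^5)+O(\kappa^5)\cdot O(\Delta/\kappa^6)=O(\Delta/\kappa)\le\Delta/2.$$

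**Step 3: add dummies.** Match each free vertex $v$ to a new dummy with dual 0. Give the new edge weight $Y(v)$ in both $w$ and $\tilde w$. This edge is tight, so the invariant holds with $\Delta/2$.

**Finishing.** When $\Delta<1$, delete all dummies. They lie on no cycle and hence in no blossom. What remains is a state on $G$ with $O(T\log nW)$ free vertices. Complete the matching with ordinary searches, in $\tilde O(n)$ time per augmentation.

The result is a minimum-weight perfect matching for $\tilde w$. Its true weight exceeds the optimum by at most $\|\tilde w-w\|_1<1$. The weights of $G$ are integers, so it is optimal.

Each scale takes $n^{1+o(1)}T$ expected time, and all numbers have $O(\log nW)$ bits. The random choices affect only the running time. The total expected time is $n^{55/37+o(1)}\log 2W$. ∎
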